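\documentclass[journal]{IEEEtran}
\usepackage[cmex10]{amsmath}
\usepackage{amssymb}
\usepackage{cite}
\usepackage{enumerate}

\newcommand{\mb}{\mathbf}
\newtheorem{theorem}{\textbf{Theorem}}
\newtheorem{lemma}{\textbf{Lemma}}
\newtheorem{corollary}{\textbf{Corollary}}
\newtheorem{definition}{\textbf{Definition}}
\newtheorem{construction}{\textbf{Construction}}

\begin{document}

\title{Superlinear Complexity of Node Computations with Few Negations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Suppose that a node in a message passing algorithm computes $n$ outgoing bits from $n$ incoming bits, using two-input AND and OR operations and at most $r$ negations. Every such computation is possible with $r=\lceil\log(n+1)\rceil$. The parity check node, the majority node and the inverter, which negates all $n$ bits, have linear complexity when $r$ is unrestricted. We obtain three results on how their complexity depends on $r$.
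First, for $r\le\lambda\log n$ the complexity is $\Omega(n\log^{(26\lambda)}n)$, where $\log^{(j)}$ is the $j$-fold logarithm. This answers a question of Tur\'an. To our knowledge, it is the first superlinear lower bound for circuits that have enough negations to compute every function.
Second, we construct inverters with $O(\lambda\log n)$ negations and complexity $O(n\log^{(\lambda)}n+\lambda n)$. Hence the lower bound is tight up to a constant factor in the number of logarithms.
Third, the least number of negations that permits linear complexity is $\log n\cdot(\log^* n)^{1+o(1)}$. That many negations suffice to simulate any circuit with linear overhead, so a superlinear lower bound against them would hold for unrestricted circuits.
\end{abstract}

\section{Introduction}

In a message passing algorithm, a node of degree $n$ receives messages $\mb{x}=(x_1,\ldots,x_n)$ and returns messages $\mb{y}=(y_1,\ldots,y_n)$, where $y_j$ depends on all incoming messages other than $x_j$. In hard-decision decoding of low-density parity-check codes \cite{Gallager62}, the messages are bits. A \emph{check node} computes
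\begin{equation}\label{eqn: check}
y_j=\bigoplus_{i\ne j}x_i,\quad j=1,\ldots,n.
\end{equation}
A variable node takes a vote, the basic case being the \emph{majority node}
\begin{equation}\label{eqn: majority}
y_j=1\iff \sum_{i\ne j}x_i\ge \lceil n/2\rceil,\quad j=1,\ldots,n.
\end{equation}

He, Cai and Zhou \cite{HCZ} studied structures that compute every $y_j$ by a tree of copies of one binary operation, such as the minimum. They showed that $3n-6$ operations are necessary and sufficient, and examined the price of low latency. Multi-input operations were treated in \cite{LHT}. In this paper a structure may combine the minimum and the maximum, that is, AND and OR, in any way. These operations preserve order, so \eqref{eqn: check} also needs negations. We examine the price of using few of them.

The central example is the \emph{inverter}
\begin{equation}\label{eqn: inverter}
y_j=\bar x_j,\quad j=1,\ldots,n,
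\end{equation}
since De Morgan's laws move all negations of a structure to its inputs. Markov \cite{Markov} proved that $\lceil\log(n+1)\rceil$ negations are necessary and sufficient for \eqref{eqn: inverter}, and Fischer \cite{Fischer} achieved this number with polynomial complexity. Beals, Nishino and Tanaka \cite{BNT} reduced the complexity to $O(n\log n)$. They recorded a question of Tur\'an: must an inverter with $O(\log n)$ depth and $O(\log n)$ negations have superlinear complexity?

We answer this question and determine the shape of the whole tradeoff. Each of \eqref{eqn: check}--\eqref{eqn: inverter} satisfies the following.
\begin{itemize}
\item With at most $\lambda\log n$ negations, the complexity is $\Omega(n\log^{(26\lambda)}n)$, whatever the depth. In particular, it is superlinear for $o(\log n\log^*n)$ negations. For \eqref{eqn: check} and \eqref{eqn: majority}, this holds even for a single outgoing message.
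\item With $O(\lambda\log n)$ negations, complexity $O(n\log^{(\lambda)}n+\lambda n)$ is achievable.
\item Linear complexity requires $\Omega(\log n\log^*n)$ negations, and is achievable with $\log n\cdot(\log^*n)^{1+o(1)}$ negations.
\end{itemize}
The lower bounds come from a general statement (Theorem~\ref{theorem: freeze}): a structure of nearly linear complexity with few negations has a large subcube of inputs on which none of its negations changes value.

The earlier lower bounds for inverters known to us are linear. The best is $8n-O(\log n)$, for $n+1$ a power of two and exactly $\log(n+1)$ negations \cite{IMT}. Superpolynomial lower bounds are known for other functions \cite{AM05,Jukna04,Kardes}, but only with fewer than $\log n$ negations. On the constructive side, Morizumi and Suzuki \cite{MS} gave an inverter of linear complexity with $\log^{1+o(1)}n$ negations. Our results are asymptotic, and their constants are far too large to guide the design of practical decoders.

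Section~\ref{section: preliminaries} fixes notation and lists the known results that we use. Section~\ref{section: structures} defines the structures. Section~\ref{section: lower} proves the lower bounds, and Section~\ref{section: upper} constructs the inverters. Section~\ref{section: tradeoff} combines the two, and Section~\ref{section: conclusion} closes with open problems. The longer proofs are in the appendices.

\section{Preliminaries}\label{section: preliminaries}

Logarithms have base two, $[n]=\{1,\ldots,n\}$, and all implied constants are absolute. Let $\exp^{(0)}z=\log^{(0)}z=z$ and
\[
\exp^{(j+1)}z=2^{\exp^{(j)}z},\quad
\log^{(j+1)}z=\max\{1,\log\log^{(j)}z\}.
\]
For $z\ge1$, $\log^*z$ is the least $j$ with $\log^{(j)}z=1$.

We identify $\mb{x}\in\{0,1\}^n$ with its set of ones. Its weight is $|\mb{x}|$ and its complement is $\bar{\mb{x}}$. A \emph{subcube} is obtained by fixing all coordinates outside a set $H$. Its \emph{dimension} is $|H|$, and its \emph{center} is the average weight of its points. To \emph{sort} a vector of length $b$ and weight $v$ is to compute $\mb{u}\in\{0,1\}^b$ with $u_q=1$ iff $q\le v$.

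The lower bounds use no outside results beyond elementary probability. The constructions use the following.
\begin{enumerate}[(P1)]
\item A vector $\mb{x}$ of length $b$ can be sorted by a network of $O(b\log b)$ comparators $(a,a')\mapsto(a\vee a',a\wedge a')$ \cite{AKS}. Given $\mb{x}$ and the complement of the sorted vector, another $O(b\log b)$ AND and OR operations compute $\bar{\mb{x}}$ \cite{BNT}. They traverse the network backwards, using
\[
\bar a=\overline{a\vee a'}\vee\big(a'\wedge\overline{a\wedge a'}\big).
\]
We call this \emph{unsorting}.
\item There is an inverter for $n$ bits with $\lceil\log(n+1)\rceil$ negations and $O(n\log(n+1))$ operations \cite{BNT}.
\item There is a constant $M$ such that for every $m$ there are permutations $\pi_1,\ldots,\pi_M$ of $[m]$ with
\[
\frac1M\sum_{h\in[M]}\sum_{i\in[m]}f_i\,g_{\pi_h(i)}\le\frac1{20}\|f\|_2\|g\|_2
\]
for all $f,g\in\mathbb{R}^m$ whose entries sum to zero. They are obtained by splitting a power of a regular expander into permutations \cite{HLW}.
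\item There are constants $D$ and $0<\alpha<1$ such that, for every even $m$, some bipartite multigraph has $m$ left vertices of degree $D$, has $m/2$ right vertices of degree $2D$, and gives every set $U$ of at most $\alpha m$ left vertices at least $3D|U|/4$ neighbors \cite{SS}.
\end{enumerate}

\section{Structures for Node Computation}\label{section: structures}

\begin{definition}
A \emph{structure} $S$ is a directed acyclic graph. Its sources are input nodes $x_1,\ldots,x_n$ and constant nodes. Every other node is a \emph{computation node}: an AND or OR node with two incoming edges, or a NOT node (a negation) with one. Some nodes are designated as outputs. Fan-out and depth are unrestricted. $S$ is \emph{monotone} if it has no NOT node.
\end{definition}

\begin{definition}
The \emph{complexity} $c(S)$ is the number of computation nodes of $S$. For $f$ one of \eqref{eqn: check}--\eqref{eqn: inverter}, $\phi_f(n,r)$ is the least complexity of a structure that computes $f$ with at most $r$ negations.
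\end{definition}

The next two lemmas are classical \cite{Fischer,Markov}.

\begin{lemma}\label{lemma: rails}
For every structure $S$, a monotone structure of complexity at most $2c(S)$ computes the outputs of $S$ and their complements from $(\mb{x},\bar{\mb{x}})$.
\end{lemma}

\begin{IEEEproof}
Represent each node by its value and its complement. An AND or OR node becomes two nodes by De Morgan's laws, and a NOT node swaps the pair.
\end{IEEEproof}

List the $r$ NOT nodes of $S$ in topological order. The \emph{pattern} $\beta(\mb{x})\in\{0,1\}^r$ is the list of values that enter them on input $\mb{x}$. For $\beta\in\{0,1\}^r$, let $S_\beta$ be $S$ with the value of the $j$-th NOT node held at $\bar\beta_j$ for every $j$. Each node of $S_\beta$ computes a monotone function. If $\beta(\mb{x})=\beta$, then every node has the same value at $\mb{x}$ in $S$ and in $S_\beta$.

\begin{lemma}\label{lemma: lex}
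If $\mb{x}\subseteq\mb{x}'$, then $\beta(\mb{x})\le\beta(\mb{x}')$ in lexicographic order.
\end{lemma}

\begin{IEEEproof}
Once the first $j-1$ NOT nodes are held constant, the value entering the $j$-th is a monotone function of the input. So the first difference between the patterns is a change from 0 to 1.
\end{IEEEproof}

\section{Structures with Few Negations}\label{section: lower}

We first show that the effect of a typical input bit can be confined to a few nodes by changing a bounded number of nearby bits. Under the uniform distribution these nearby bits have the required values with constant probability. This gives a subcube of linear dimension on which $\frac14\log n$ negations are constant. We then repeat the argument inside the subcube.

\subsection{Quiet Inputs}

Let $S$ have $n$ input nodes and at most $\kappa n$ nodes in total, where $\kappa$ is a positive integer. Put
\begin{equation}\label{eqn: parameters}
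\begin{aligned}
d&=20\kappa, & \Delta&=240\kappa,\\
R&=40\Delta^{d+1}, & K&=\Delta^{2Rd+1}.
\end{aligned}
\end{equation}
A node is \emph{heavy} if it meets more than $\Delta$ edges, and \emph{light} otherwise. A node is \emph{special} if it is heavy or has an edge into a heavy node. There are at most $2\kappa n$ edges, hence at most $4\kappa n/\Delta$ heavy nodes and at most $12\kappa n/\Delta=n/20$ special nodes.

\emph{Distances} are measured in the undirected graph induced by the light nodes. At most $\Delta^{\rho+1}$ nodes lie within distance $\rho$ of a given node. For a light node $v$, let $B_\rho(v)$ be the set of $j\in[n]$ such that $x_j$ is light and within distance $\rho$ of $v$. Let $B(i)=B_{2Rd}(x_i)$ if $x_i$ is light, and $B(i)=\emptyset$ otherwise. Then $|B(i)|\le K$, and $j\in B(i)$ iff $i\in B(j)$. These sets depend only on the graph of $S$.

\begin{definition}
An index $i$ is \emph{quiet} at $\mb{x}$ if flipping the $i$-th bit of $\mb{x}$ changes the values of at most $d$ nodes, none of which is special or a NOT node.
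\end{definition}

\begin{lemma}\label{lemma: local}
Fix any $\beta$, and let $\mb{x}$ have at least $2n/5$ zeros. For at least $n/4$ indices $i\notin\mb{x}$, we have $i\in B(i)$ and there is an $\mb{x}'$ with
\[
\mb{x}\subseteq\mb{x}'\subseteq(\mb{x}\cup B(i))\setminus\{i\}
\]
such that $i$ is quiet at $\mb{x}'$ in $S_\beta$.
\end{lemma}

\begin{IEEEproof}
See Appendix~\ref{appendix: local}.
\end{IEEEproof}

\subsection{Holding the Negations Constant}

\begin{lemma}\label{lemma: round}
There is a constant $\kappa_0$ with the following property. Let $\kappa\ge\kappa_0$ be an integer and $n\ge\exp^{(5)}\kappa$. Let $S$ have $n$ input nodes, at most $\kappa n$ nodes, and at most $\frac14\log n$ NOT nodes. Then all NOT nodes are constant on some subcube of dimension at least $\kappa n/\exp^{(4)}\kappa$ whose center is within $n^{2/3}$ of $n/2$.
\end{lemma}

\begin{IEEEproof}
See Appendix~\ref{appendix: round}.
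\end{IEEEproof}

We take $\kappa_0$ large enough for the numerical estimates below.

\begin{theorem}\label{theorem: freeze}
Let $\lambda\ge1$ and $\kappa\ge\kappa_0$ be integers, and let $n\ge\exp^{(26\lambda)}\kappa$. Let $S$ have $n$ input nodes, at most $\kappa n$ nodes, and at most $\lambda\log n+1$ NOT nodes. Then all NOT nodes are constant on some subcube of dimension at least $n/\log n$ whose center is within $n^{3/4}$ of $n/2$.
\end{theorem}

\begin{IEEEproof}
Let $J=5\lambda+1$ and $\gamma_j=\exp^{(4j)}\kappa$. Since $4J+2\le26\lambda$, we have $\gamma_J\le\log\log n$. We build nested subcubes $Q_0=\{0,1\}^n,Q_1,\ldots,Q_J$ with dimensions $n_j\ge\kappa n/\gamma_j\ge n/\log n$.

Given $Q_j$ with $j<J$, turn the fixed inputs and the NOT nodes already made constant into constant nodes. The resulting structure has $n_j$ input nodes and at most $\kappa n\le\gamma_jn_j$ nodes. Select its first $\lfloor\frac14\log n_j\rfloor\ge\frac15\log n$ NOT nodes in topological order, or all of them if there are fewer. Keep only the input nodes, the selected nodes, and the nodes with a path to a selected node. No other NOT node remains.

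We have $n_j\ge\log n\ge2^{\gamma_{j+1}}=\exp^{(5)}\gamma_j$. So Lemma~\ref{lemma: round} applies with $\gamma_j$ in place of $\kappa$. It gives $Q_{j+1}\subseteq Q_j$ on which the selected nodes are constant, with
\[
n_{j+1}\ge\gamma_jn_j/\gamma_{j+1}\ge\kappa n/\gamma_{j+1}.
\]
The centers of $Q_{j+1}$ and $Q_j$ differ by at most $n_j^{2/3}$.

As $\frac J5\log n\ge\lambda\log n+1$, all NOT nodes are constant on $Q_J$. Its center is within $Jn^{2/3}\le n^{3/4}$ of $n/2$.
\end{IEEEproof}

\begin{theorem}\label{theorem: lower}
For $f$ one of \eqref{eqn: check}--\eqref{eqn: inverter}, $n\ge3$, and every integer $\lambda\ge1$,
\[
\phi_f(n,\lambda\log n)=\Omega\big(n\log^{(26\lambda)}n\big).
\]
For \eqref{eqn: check} and \eqref{eqn: majority}, the bound already holds for computing $y_n$ alone.
\end{theorem}

\begin{IEEEproof}
Let $\kappa=\lfloor\log^{(26\lambda)}n\rfloor$. If $\kappa<\kappa_0$, the trivial bound $n-2$ suffices. Otherwise $n\ge\exp^{(26\lambda)}\kappa$. Suppose that $S$ has at most $\lambda\log n$ negations and $c(S)\le(\kappa-1)n-3$. We may assume that $S$ has at most two constant nodes. Attach one more NOT node to the output $y_n$, and let $Q$ be the subcube given by Theorem~\ref{theorem: freeze}.

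On $Q$, the output $y_n$ is constant and all outputs are monotone. However, parity is not constant on $Q$, since $Q$ has a free coordinate other than $n$. The vote \eqref{eqn: majority} is not constant on $Q$, since $Q$ has points of weight below $n/2-2$ and above $n/2+2$. Finally, $\bar x_i$ is not monotone on $Q$ when $i$ is a free coordinate. In each case $S$ fails to compute $f$.
\end{IEEEproof}

Theorem~\ref{theorem: freeze} also applies to encoding. On the subcube, a maximal chain of messages is mapped to an increasing chain of more than $n/\log n$ codewords. If the code has length $O(n)$, two of them are at distance $O(\log n)$. Hence encoding any asymptotically good binary code obeys the bound of Theorem~\ref{theorem: lower}, although some such codes have linear encoding complexity when negations are free \cite{Spielman}.

\section{Low-Complexity Inverters}\label{section: upper}

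We first build an inverter that may be wrong in a small fraction of positions. We then show how $O(\log n)$ further negations shrink this fraction exponentially. Throughout this section, $n$ is a power of two; other lengths are padded with zeros.

\subsection{Approximate Inverters}

The following lemma uses the familiar subsampling of sorted lists, as in \cite{MP}.

\begin{lemma}\label{lemma: count}
Let $m$ and $1/\epsilon\ge2$ be powers of two. A monotone structure of complexity $O(m\log(1/\epsilon))$ maps each $\mb{x}\in\{0,1\}^m$ to a vector of length at most $2/\epsilon$ whose fraction of ones is within $\epsilon$ of $|\mb{x}|/m$.
\end{lemma}

\begin{IEEEproof}
For $m\le2/\epsilon$, return $\mb{x}$. Otherwise let $w_i=2^{i+1}/\epsilon$. In step $i=1,2,\ldots$, provided that the current length is at least $w_i^2$, sort blocks of length $w_i^2$ and keep every $w_i$-th entry. This changes the fraction of ones by at most $1/w_i$, and $\sum_i1/w_i\le\epsilon/2$. In the first step where the length is below $w_i^2$, sort the whole vector, keep $2/\epsilon$ evenly spaced entries, and stop. This changes the fraction by at most $\epsilon/2$. By (P1), step $i$ costs $O(2^{-i}m\log w_i)$.
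\end{IEEEproof}

In the next construction, $\ell_0$ is a sufficiently large constant. The bits are regrouped until almost all blocks have nearly the same weight. After sorting, only a short window of each block is then in doubt.

\begin{construction}[$A_{n,\ell}$, for an integer $\ell\ge\ell_0$]\label{construction: approximate}
If $\ell^2\ge\log n$, return the inverter of (P2). Otherwise put $b=2^{8\ell}$, $w=2^{6\ell}$ and $\epsilon=1/(32b)$.
\begin{enumerate}[({A}1)]
\item Start with $n$ blocks of length one. For $j=0,\ldots,8\ell-1$, divide the blocks into $m=n/2^{j+1}$ left blocks and $m$ right blocks. Candidate $h\in[M]$ joins the $i$-th left block to the $\pi_h(i)$-th right block, with $\pi_h$ from (P3). For each candidate, sort the joined blocks. For each $q\in[2^{j+1}]$, apply Lemma~\ref{lemma: count} to their $q$-th entries. This estimates, within $\epsilon m$, the number $N_q$ of joined blocks of weight at least $q$. Choose a candidate that minimizes the estimate of $\sum_q(2q-1)N_q$, and regroup the bits accordingly.
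\item Use Lemma~\ref{lemma: count} to estimate $\mu=|\mb{x}|/n$ within $\epsilon$ by $\tilde\mu$. Take the largest multiple of $w$ not exceeding $\tilde\mu b-3w/2$, and let $a$ be the point of $[0,b-4w]$ nearest to it.
\item Sort each of the $n/b$ blocks into $(u_1,\ldots,u_b)$ and extract its window $(u_{a+1},\ldots,u_{a+4w})$. Apply $A_{n',8\ell}$ to the concatenation of all windows, where $n'=4wn/b$.
\item For each block, form the vector consisting of $a$ zeros, the $4w$ bits returned for its window, and $b-a-4w$ ones. Use it in place of $\bar{\mb{u}}$ to unsort the block. Undo the regroupings of (A1).
\end{enumerate}
\end{construction}

\begin{lemma}\label{lemma: approximate}
$A_{n,\ell}$ can be realized with complexity $O(n\ell^2)$ and $O(\log(n+1))$ negations. For every $\mb{x}$, its output differs from $\bar{\mb{x}}$ in at most $2^{-\ell}n$ positions.
\end{lemma}

\begin{IEEEproof}
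See Appendix~\ref{appendix: approximate}.
\end{IEEEproof}

\subsection{Removing the Errors}

Given an estimate $\mb{z}$ of $\bar{\mb{x}}$, we move the few blocks that contain errors into a short array and invert them again. The routing is a parallel matching procedure on expanders, of the kind used by Pippenger \cite{Pippenger}. Below, $b_0$ and $C_1$ are sufficiently large constants.

\begin{construction}[For a power of two $b$ with $b_0\le b\le\sqrt n$]\label{construction: repair}
Let $t=\lceil b^{1/3}\rceil$ and $m=n/b$. Divide $\mb{x}$ and $\mb{z}$ into $m$ blocks of length $b$.
\begin{enumerate}[(B1)]
\item For each block, compute $p=\bigvee_i(x_i\wedge z_i)$ and $q=\bigwedge_i(x_i\vee z_i)$ over its positions, and negate both. \emph{Mark} the block iff $p\vee\bar q=1$. Identify the blocks with $m$ vertices, each holding its part of $\mb{x}$.
\item For $j=0,\ldots,\log b-1$, regard the current $m/2^j$ vertices as the left side of the graph in (P4), and make the marked vertices \emph{active}. Call an edge \emph{free} if it is the only edge joining its right end to an active vertex. Repeat $t$ times: simultaneously, each active vertex with a free edge picks its first free edge and becomes inactive. Send the $b$ bits of each vertex along its picked edge, if any. The right vertices become the current vertices. Those that received bits are marked, and the others hold zeros.
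\item Negate the $n/b$ bits held by the last $m/b$ vertices, and send them back along the picked edges. Output the returned bits in the marked blocks (zeros if none return), and the bits of $\mb{z}$ in the other blocks.
\item Let $\ell=\lceil C_1t\log^2b\rceil$. Replace the negations in (B1) by one copy of $A_{2n/b,\ell}$, and those in (B3) by one copy of $A_{n/b,\ell}$.
\end{enumerate}
\end{construction}

\begin{lemma}\label{lemma: repair}
Construction~\ref{construction: repair} can be realized with complexity $O(n)$ and $O(\log n)$ negations. If $\mb{z}$ differs from $\bar{\mb{x}}$ in at most $\alpha n/b^2$ positions, then the output differs from $\bar{\mb{x}}$ in at most $2^{-t}n$ positions.
\end{lemma}

\begin{IEEEproof}
See Appendix~\ref{appendix: repair}.
\end{IEEEproof}

\begin{theorem}\label{theorem: upper}
For every integer $\lambda\ge1$, there is an inverter for $n\ge2$ bits with $O(\lambda\log n)$ negations and complexity $O(n\log^{(\lambda)}n+\lambda n)$.
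\end{theorem}

\begin{IEEEproof}
Start with $A_{n,\ell_1}$, where $\ell_1=\lceil\log^{(\lambda+1)}n\rceil+C_2$ for a large integer constant $C_2$. Its complexity is $O(n\log^{(\lambda)}n)$.

Suppose that the current estimate has at most $2^{-\ell}n$ errors, with $\ell\ge\ell_1$. If $\ell>\log n$, it is exact. Otherwise let $b$ be the largest power of two with $b^2\le\alpha2^\ell$. Then $b_0\le b\le\sqrt n$ and $b^{1/3}\ge2^{\ell/7}$, because $C_2$ is large. Lemma~\ref{lemma: repair} therefore raises $\ell$ to at least $2^{\ell/7}$, and two applications raise it to at least $2^\ell$. Since $\exp^{(\lambda)}\ell_1>\log n$, at most $2\lambda$ applications make the estimate exact.
\end{IEEEproof}

\subsection{Linear Complexity}

For $\lambda=\log^*n$, Theorem~\ref{theorem: upper} gives complexity $O(n\log^*n)$. To remove the last factor, we split a sorted block into a coarse part and a fine part. This device is in the spirit of \cite{AMT,MS}, and we do not claim it as new.

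\begin{lemma}\label{lemma: double}
Let $\kappa\ge2$ and $r\ge\lceil\log(n+1)\rceil$. Suppose that every power of two $m\le n$ has an inverter with complexity at most $\kappa m$ and at most $r$ negations. Then every such $m$ has an inverter with complexity $O(m\log\kappa)$ and at most $2r$ negations.
\end{lemma}

\begin{IEEEproof}
Let $w$ be the least power of two with $w\ge\kappa$. If $m<w^2$, use (P2). Otherwise sort blocks of length $w^2$, and write each sorted block row by row as a $w\times w$ array $(u_{i,q})$. Let $e_i=u_{i,w}$ and $e_0=1$.

One inverter for $m/w$ bits gives $\bar e_1,\ldots,\bar e_w$ for all blocks. The bit $\sigma_i=e_{i-1}\wedge\bar e_i$ indicates the first row that contains a zero. Compute $z_q=\bigvee_i(\sigma_i\wedge u_{i,q})$. A second inverter for $m/w$ bits gives all $\bar z_q$. Then
\[
\bar u_{i,q}=\bar e_{i-1}\vee(\sigma_i\wedge\bar z_q),
\]
and we unsort. The complexity is $O(m\log w)+2\kappa m/w$.
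\end{IEEEproof}

\begin{theorem}\label{theorem: linear}
There is an inverter for $n$ bits with complexity $O(n)$ and
$\log n\cdot\log^*n\cdot2^{O(\log^*\log^*n)}$ negations.
\end{theorem}

\begin{IEEEproof}
By Theorem~\ref{theorem: upper}, the hypothesis of Lemma~\ref{lemma: double} holds with $\kappa=O(\log^*n)$ and $r=O(\log n\log^*n)$. While $\kappa$ exceeds a suitable constant, two applications of the lemma reduce it to at most $\log\kappa$. So $O(\log^*\kappa)$ applications reduce it to a constant.
\end{IEEEproof}

\section{Tradeoff between Complexity and Negations}\label{section: tradeoff}

\begin{theorem}\label{theorem: tradeoff}
There is a constant $C$ such that the following hold for $f$ one of \eqref{eqn: check}--\eqref{eqn: inverter}.
\begin{enumerate}[(C1)]
\item For all integers $\lambda$ with $C\le\lambda\le\log^*n$,
\[
\Omega\big(n\log^{(26\lambda)}n\big)\le\phi_f(n,\lambda\log n)\le O\big(n\log^{(\lfloor\lambda/C\rfloor)}n\big).
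\]
\item If $\phi_f(n,r(n))=O(n)$, then $r(n)=\Omega(\log n\log^*n)$. Conversely, $\phi_f(n,r(n))=O(n)$ for some $r(n)=\log n\cdot(\log^*n)^{1+o(1)}$.
\end{enumerate}
\end{theorem}

\begin{IEEEproof}
The lower bound in (C1) is Theorem~\ref{theorem: lower}. If $\phi_f(n,r(n))=O(n)$, the same theorem with $\lambda=\lceil r(n)/\log n\rceil$ gives $\log^{(26\lambda)}n=O(1)$. Hence $26\lambda\ge\log^*n-O(1)$.

With unrestricted negations, each $f$ has complexity $O(n)$. For \eqref{eqn: check}, use the $3n-6$ XOR operations of \cite{HCZ}. For \eqref{eqn: majority}, compute $|\mb{x}|$ in binary with $O(n)$ operations (see, e.g., \cite{Sergeev}). Then $y_j=1$ iff $|\mb{x}|>\lceil n/2\rceil$, or $|\mb{x}|=\lceil n/2\rceil$ and $x_j=0$. By Lemma~\ref{lemma: rails}, each $f$ is thus computed by an inverter followed by $O(n)$ AND and OR nodes.

Theorem~\ref{theorem: linear} now gives the converse in (C2). For (C1), apply Theorem~\ref{theorem: upper} with $\lambda'=\lfloor\lambda/C\rfloor$, where $C\ge2$ is large enough that at most $\lambda\log n$ negations are used. The term $\lambda'n$ is absorbed, since $\log^{(\lambda')}n\ge\log^*n-\lambda'\ge\lambda'$.
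\end{IEEEproof}

Lemma~\ref{lemma: rails} and Theorem~\ref{theorem: linear} also give the following.

\begin{corollary}\label{corollary: barrier}
Every structure $S$ with $n$ inputs is equivalent to one with complexity $2c(S)+O(n)$ and $\log n\cdot(\log^*n)^{1+o(1)}$ negations.
\end{corollary}

A superlinear lower bound against that many negations would therefore be a superlinear lower bound for unrestricted Boolean circuits. No such bound is known for a polynomial-time function with $O(n)$ outputs. Theorem~\ref{theorem: lower} comes within a factor $(\log^*n)^{o(1)}$ of this number of negations.

\section{Conclusion}\label{section: conclusion}

With $\lambda\log n$ negations and $C\le\lambda\le\log^*n$, the check node, the majority node and the inverter all have complexity $n\log^{(\Theta(\lambda))}n$. The complexity is superlinear for every fixed $\lambda$, which answers Tur\'an's question without any assumption on depth. It becomes linear at $\log n\cdot(\log^*n)^{1+o(1)}$ negations.

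We have not determined the exact number of logarithms for a given $\lambda$, or whether $O(\log n\log^*n)$ negations suffice for linear complexity. We have also not optimized the latency of the constructions.

\appendices

\section{Proof of Lemma~\ref{lemma: local}}\label{appendix: local}

All values in this proof are taken in $S_\beta$, where every node is monotone. For a light node $v$, an integer $\rho\ge0$, and $0\le i\le n$, let $v[\rho,i]$ be the value of $v$ at the input
\[
\mb{x}\cup(B_\rho(v)\cap[i]),
\]
where $[0]=\emptyset$. This value is nondecreasing in both $\rho$ and $i$. We say that $i$ \emph{owns} $v$ at radius $\rho$ if $v[\rho,i-1]=0$ and $v[\rho,i]=1$. At a given radius, a node has at most one owner. If $i\notin\mb{x}$ and $x_i$ is light, then $i$ owns $x_i$.

\emph{Choice of the radius:} Consider the $R$ radii $d,3d,\ldots,(2R-1)d$. An index $i$ with $x_i$ light is \emph{unstable} at radius $\rho$ if some node $v$ within distance $d$ of $x_i$ satisfies
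\[
v[\rho-d,k]\ne v[\rho+d,k]\quad\text{for some }k\in\{i-1,i\}.
\]
For fixed $v$ and $k$, monotonicity in $\rho$ allows this for at most one of the $R$ radii. So each index is unstable at no more than $2\Delta^{d+1}=R/20$ radii. Fix a radius $\rho$ at which at most $n/20$ indices are unstable.

\emph{Choice of the indices:} From the indices $i\notin\mb{x}$, discard
\begin{itemize}
\item the unstable ones;
\item those that own more than $d$ nodes;
\item those for which $x_i$ is heavy or $i$ owns a special node.
\end{itemize}
The second group has at most $\kappa n/d=n/20$ members. The third has at most $n/20$, because each special node accounts for at most one index. At least $2n/5-3n/20=n/4$ indices remain. Fix one of them, $i$. Since $x_i$ is light, $i\in B(i)$. Put
\[
\mb{x}'=\mb{x}\cup(B_\rho(x_i)\cap[i-1]).
\]
Then $\mb{x}\subseteq\mb{x}'\subseteq(\mb{x}\cup B(i))\setminus\{i\}$. Let $F$ be the set of nodes whose values differ at $\mb{x}'$ and $\mb{x}'\cup\{i\}$.

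\emph{Nearby nodes of $F$ are owned by $i$:} Let $v\in F$ be light and within distance $d$ of $x_i$. Then
\[
B_{\rho-d}(v)\subseteq B_\rho(x_i)\subseteq B_{\rho+d}(v).
\]
The node $v$ is 0 at $\mb{x}'$, so $v[\rho-d,i-1]=0$. It is 1 at $\mb{x}'\cup\{i\}$, so $v[\rho+d,i]=1$. Since $i$ is not unstable, it follows that $v[\rho,i-1]=0$ and $v[\rho,i]=1$. Thus $i$ owns $v$.

\emph{All nodes of $F$ are owned by $i$:} Every node of $F$ other than $x_i$ has an incoming edge from $F$. So every node of $F$ is reached from $x_i$ by a directed path inside $F$. If some node of $F$ is not owned by $i$, let $x_i=v_0,v_1,\ldots,v_h$ be a shortest such path ending at a node not owned by $i$. Then $i$ owns $v_0,\ldots,v_{h-1}$, so $h\le d$ and these nodes are not special. In particular, $v_h$ is light. Hence $v_h$ is within distance $d$ of $x_i$, and $i$ owns it by the previous paragraph. This is a contradiction.

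Therefore $|F|\le d$, and $F$ has no special node. It has no NOT node, as these are constant in $S_\beta$. So $i$ is quiet at $\mb{x}'$.

\section{Proof of Lemma~\ref{lemma: round}}\label{appendix: round}

Use the parameters in \eqref{eqn: parameters}, and let
\[
\chi=\Delta^{2d+1},\qquad\theta=2^{-K}/(16\chi).
\]
We have $\log K=2^{O(\kappa\log\kappa)}$. So for large $\kappa_0$,
\begin{equation}\label{eqn: sizes}
\max\{K2^K,\kappa/\theta\}\le\exp^{(4)}\kappa\le\log n\le n^{1/4}/16.
\end{equation}

\emph{Few edges of the cube change the pattern:} Let $E$ be the number of edges of $\{0,1\}^n$ whose two ends have different patterns. There are at most $n^{1/4}$ patterns. By Lemma~\ref{lemma: lex}, each maximal chain of the cube contains at most $n^{1/4}$ such edges. A uniformly random maximal chain uses a uniformly random edge between weights $h$ and $h+1$, for each $h$. The number of edges between these weights is $n\binom{n-1}{h}\le2^n\sqrt n$. Hence $E\le2^nn^{3/4}$.

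Call a pair $(\mb{x},i)$ \emph{bad} if $\beta(\mb{x}\cup B(i))\ne\beta(\mb{x})$. Then one of the $E$ edges lies on an increasing path from $\mb{x}$ to $\mb{x}\cup B(i)$. If this edge has direction $j$, then $i\in B(j)$, and the edge determines $\mb{x}$ outside $B(i)$. So each edge accounts for at most $K2^K$ pairs. By \eqref{eqn: sizes}, there are at most $K2^KE\le2^nn/16$ bad pairs.

\emph{Many indices are quiet:} By Chebyshev's inequality, at least $3/4$ of all $\mb{x}$ have at least $2n/5$ zeros. For each of them, apply Lemma~\ref{lemma: local} with $\beta=\beta(\mb{x})$. This gives at least $3\cdot2^nn/16$ pairs $(\mb{x},i)$, each with an associated $\mb{x}'$. At least $2^nn/8$ of these pairs are not bad. For such a pair,
\[
\mb{x}\subseteq\mb{x}'\subseteq\mb{x}'\cup\{i\}\subseteq\mb{x}\cup B(i),
\]
and Lemma~\ref{lemma: lex} shows that all four points have pattern $\beta(\mb{x})$. So $i$ is quiet at $\mb{x}'$ in $S$ itself. The map $(\mb{x},i)\mapsto(\mb{x}',i)$ is at most $2^K$-to-one. Thus a uniformly random input has, on average, at least $2^{-K}n/8$ quiet indices in $S$.

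Color the light input nodes with $\chi$ colors so that two nodes of the same color are at distance more than $2d$. A greedy coloring does this. For a color class $I$, let $H(\mb{x})$ be the set of indices in $I$ that are quiet at $\mb{x}$. Quiet indices have light input nodes, so some class $I$ satisfies $\mathbb{E}|H(\mb{x})|\ge2\theta n$. Fix this class. Since $|H(\mb{x})|\le n$,
\begin{equation}\label{eqn: large}
\Pr\big[|H(\mb{x})|\ge\theta n\big]\ge\theta.
\end{equation}

\emph{Quiet indices do not interact:} Let $i,j\in H(\mb{x})$ be distinct. Let $F_i$ and $F_j$ be the sets of nodes changed by flipping bit $i$ and bit $j$ of $\mb{x}$, respectively. Let $F_i^+$ consist of $F_i$ and all nodes with an incoming edge from $F_i$, and define $F_j^+$ likewise.

Each node of $F_i$ is reached from $x_i$ by a directed path inside $F_i$. Also, $|F_i|\le d$ and $F_i$ has no special node. So the nodes of $F_i^+$ are light and within distance $d$ of $x_i$. The same holds for $j$, and therefore $F_i^+\cap F_j^+=\emptyset$.

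Take the node values at $\mb{x}$ and flip them on $F_i\cup F_j$. At a computation node outside $F_j^+$, the node and its operands now have the values obtained by flipping bit $i$ alone, so its operation is respected. The same is true outside $F_i^+$, and every node is outside one of the two sets. These are therefore the node values obtained by flipping both bits. Consequently, $j$ remains quiet after bit $i$ is flipped.

The index $i$ also remains quiet after bit $i$ is flipped. Applying the argument from both ends of that edge, we see that flipping a bit in $H(\mb{x})$ leaves the set $H(\mb{x})$ unchanged. Let $Q(\mb{x})$ be the subcube through $\mb{x}$ whose free coordinates are $H(\mb{x})$. Then $H$ is constant on $Q(\mb{x})$, so these subcubes partition $\{0,1\}^n$. Every edge of $Q(\mb{x})$ flips a quiet index, so all NOT nodes are constant on $Q(\mb{x})$.

\emph{Choice of the subcube:} By Chebyshev's inequality, the weight of a random input differs from $n/2$ by more than $n^{2/3}$ with probability at most $n^{-1/3}/4$. If the center of a subcube differs from $n/2$ by more than $n^{2/3}$, then so do the weights of at least half of its points. The subcubes of the partition with such centers thus have total measure at most $n^{-1/3}/2$, which is less than $\theta$ by \eqref{eqn: sizes}. By \eqref{eqn: large}, one of the other subcubes has dimension at least $\theta n\ge\kappa n/\exp^{(4)}\kappa$.

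\section{Proof of Lemma~\ref{lemma: approximate}}\label{appendix: approximate}

The case $\ell^2\ge\log n$ is (P2). Assume $n>2^{\ell^2}$, and argue by induction on $n$.

\emph{Block weights:} For the blocks of length $2^j$ in (A1), with weights $v_B$, let
\[
V_j=\sum_B(v_B-\mu2^j)^2.
\]
Then $V_0\le n$. Let $f$ and $g$ list the values $v_B-\mu2^j$ for the left and right blocks. Candidate $h$ would give
\[
V_{j+1}=V_j+2\sum_if_ig_{\pi_h(i)}.
\]
The means of $f$ and $g$ are opposite, so they contribute a nonpositive amount to the last sum. Applying (P3) after subtracting the means shows that the average of $V_{j+1}$ over the candidates is at most
\[
V_j+\|f\|_2\|g\|_2/10\le1.05\,V_j.
\]
The sum $\sum_q(2q-1)N_q$ is the sum of the squared weights of the joined blocks. It differs from $V_{j+1}$ by an amount independent of the candidate. It is estimated within $\epsilon m4^{j+1}\le\epsilon nb=n/32$. So the chosen candidate satisfies $V_{j+1}\le1.05\,V_j+n/16$. As $1.05+1/16<2^{1/4}$, induction gives $V_j\le2^{j/4}n$. In particular, $V_{8\ell}\le2^{2\ell}n$.

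\emph{Errors:} The final blocks with $|v_B-\mu b|>w$ contain at most $bV_{8\ell}/w^2=2^{-2\ell}n$ bits in total. Every other block has $|v_B-\tilde\mu b|\le3w/2$, and hence $a\le v_B\le a+4w$. If the window of such a block is inverted correctly, then the vector formed in (A4) equals $\bar{\mb{u}}$, and the block is inverted correctly.

The recursive call has length $n'=2^{2-2\ell}n$ and makes at most $2^{-8\ell}n'$ errors. Each error affects one block, so these errors affect at most $2^{2-2\ell}n$ bits. Altogether there are at most $5\cdot2^{-2\ell}n\le2^{-\ell}n$ errors.

\emph{Cost:} In each of the $8\ell$ stages of (A1), sorting and Lemma~\ref{lemma: count} cost $O(n\ell)$. The choice of a candidate is a polynomial-time function of $2^{O(\ell)}$ bits. By (P2) and Lemma~\ref{lemma: rails}, the indicator bits of the candidates are computed exactly with $O(\ell)$ negations and complexity $2^{O(\ell)}$. This is at most $n$, since $\ell\ge\ell_0$ and $n>2^{\ell^2}$. Given the indicators, regrouping the bits and later undoing it take $O(n)$ AND and OR nodes.

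In the same way we obtain the indicators of the at most $b/w$ possible values of $a$, together with the bits $[q>a+4w]$ for $q\in[b]$. Each position lies in at most four possible windows. So extracting the windows and forming the vectors in (A4) take $O(n)$ AND and OR nodes. Sorting and unsorting cost $O(n\ell)$.

One level of the recursion thus has complexity $O(n\ell^2)$ and $O(\ell^2)$ negations. Since $n'(8\ell)^2\le n\ell^2/2$, the total complexity is $O(n\ell^2)$. The parameter $\ell$ grows by a factor of 8 at each level, and $\ell^2<\log n$ at every level but the last. These levels use $O(\log n)$ negations in total, as does the last one by (P2).

\section{Proof of Lemma~\ref{lemma: repair}}\label{appendix: repair}

Let $S^\circ$ be the structure described by (B1)--(B3), with true negations.

\emph{Errors of $S^\circ$:} A block is marked iff $x_i=z_i$ somewhere in it, that is, iff it contains an error. So at most $\alpha m/b$ blocks are marked. In (B2), the number of marked vertices never increases, so it is at most $\alpha m/2^j$ at level $j$, and (P4) applies to every active set $U$.

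The $D|U|$ edges from $U$ reach at least $3D|U|/4$ right vertices. At least $D|U|/2$ of these receive exactly one such edge. So at least half of $U$ has a free edge and becomes inactive. Once an edge is picked, its right end has no active neighbor left. Hence no right vertex receives two blocks.

At each level, at most a fraction $2^{-t}$ of the marked vertices fail to pick an edge. A block that passes all $\log b$ levels is inverted and returned correctly. The number of errors of $S^\circ$ is therefore at most
\[
b\cdot\log b\cdot2^{-t}\alpha m/b\le2^{-t}n/2.
\]

\emph{Cost of $S^\circ$:} Step (B1) gives each mark and its complement $\bar p\wedge q$. In one iteration of (B2), each vertex updates a bounded number of bits from bounded information about the vertices at most two edges away. By Lemma~\ref{lemma: rails}, this is done without negations, in constant depth and with bounded fan-out. All iterations together cost $\sum_jO(tm/2^j)=O(n)$.

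At each level, every bit that is sent or returned is an OR, over the edges at a vertex, of the AND of a data bit with the indicator that the edge was picked. This costs $\sum_jO(bm/2^j)=O(n)$. The only negations in $S^\circ$ are the $2n/b$ in (B1) and the $n/b$ in (B3).

\emph{Effect of (B4):} A directed path that starts at a NOT node of $S^\circ$ has length $O(t\log b)$, and its nodes have fan-out $O(b)$. So each NOT node has paths to at most $L=2^{O(t\log^2b)}$ outputs.

There is no path between two NOT nodes of the same step, so (B4) creates no cycle. Lemma~\ref{lemma: approximate} holds for every input. Hence, on any input, the final structure behaves like $S^\circ$ with at most $2^{-\ell}\cdot3n/b$ NOT nodes giving the wrong value. An output that is not reachable from these nodes has the same value as in $S^\circ$. For large $C_1$ we have $3L2^{-\ell}\le2^{-t}/2$, so (B4) adds at most $2^{-t}n/2$ errors.

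The two approximate inverters use $O(\log n)$ negations. Their complexity is $O(n\ell^2/b)=O(n)$, because $\ell^2=O(b^{2/3}\log^4b)$.

\end{document}
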